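\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\VM}{\mathcal V_M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Schr\"odinger with a weak type potential]{The Schr\"odinger equation with a large real potential of weak type in time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q41, 35B45, 35B44, 35Q55}
\keywords{Schr\"odinger equation, time-dependent potential, Strichartz estimates, Carleman estimates.}
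\maketitle

{\bf Abstract.}
{\em We prove all the global Strichartz estimates for the Schr\"odinger equation with a real potential satisfying $\|V(t)\|_{L^{s,\infty}}\le M|t|^{-1/r}$, where $1/r+n/(2s)=1$ and $1<r<\infty$. The constant $M$ is arbitrary, and no regularity, localization or spectral condition is imposed. Counterexamples show that no larger monotone bound is allowed, that the Strichartz constant must grow exponentially, and that the result fails for complex potentials and for $r=1$. As an application we bound from below the blow-up rate of the mass-critical nonlinear equation, for nonradial data of any mass.}

\section{Introduction}

Strichartz estimates are the usual way to measure dispersion for rough data, and it is natural to ask which perturbations of the free flow preserve them. We study this question for
\begin{equation}\label{eq}
 i\partial_tu+\Delta u=V(t,x)u+F(t,x),\qquad u(t_0)=u_0\in L^2(\R^n),\qquad n\ge2 .
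\end{equation}
A pair $(p,q)$ is \emph{admissible} if $2/p+n/q=n/2$, $2\le p\le\infty$ and $2\le q<\infty$. For $V=0$ and any admissible pairs $(p,q)$, $(\tilde p,\tilde q)$ one has \cite{KT}
\begin{equation}\label{str}
 \|u\|_{L^pL^q}\le C_V\bigl(\|u_0\|_{L^2}+\|F\|_{L^{\tilde p'}L^{\tilde q'}}\bigr),
\end{equation}
where $L^pL^q=L^p_t(\R;L^q_x)$.

D'Ancona, Pierfelice and Visciglia \cite[Theorem 1.1]{DPV} proved \eqref{str} for every real $V\in L^rL^s$ with $r<\infty$ and
\begin{equation}\label{crit}
 \frac1r+\frac n{2s}=1 .
\end{equation}
(Their equation is the complex conjugate of \eqref{eq}.) They also showed that \eqref{crit} is necessary. Their proof cuts the time axis into finitely many intervals on which $V$ is small. Other results cover small singular potentials \cite{RS,Pi}, Wiener amalgam spaces \cite{CN}, and large periodic or moving potentials under spectral assumptions \cite{Go,Be}. To our knowledge, none applies to large potentials which have the same strength at every scale, such as $|t|^{-1}W(x/\sqrt{|t|})$ with a general $W\in L^s$. These just fail to be in $L^rL^s$, both at $t=0$ and at $t=\infty$, and no finite subdivision makes them small.

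We show that \eqref{str} holds for all such potentials, provided they are real.

\begin{definition}
Let $1<r<\infty$, let $s$ be given by \eqref{crit}, and fix $\sigma\in\,]r,\infty]$. We set
\[
 [V]=\sup_{T>0}\;T^{\frac1r-\frac1\sigma}\,\|V\|_{L^\sigma(\{T<|t|<2T\};\,L^{s,\infty}(\R^n))},
\]
where $L^{s,\infty}$ is weak $L^s$. A \emph{solution} of \eqref{eq} is a function $u\in C_tL^2$ which, on each compact interval not containing $t=0$, lies in all admissible spaces $L^pL^q$ and satisfies Duhamel's formula.
\end{definition}

\begin{theorem}\label{th1}
Let $V$ be real with $[V]<\infty$. Let $t_0\in\R$, $u_0\in L^2$ and $F\in L^{\tilde p'}L^{\tilde q'}$ with $(\tilde p,\tilde q)$ admissible. Then \eqref{eq} has a unique solution $u\in C(\R;L^2)$. It satisfies \eqref{str} for all admissible $(p,q)$, endpoints included, with
\[
 C_V\le C\exp\bigl((2+[V])^\beta\bigr),\qquad \beta=\beta(n,r,\sigma),\quad C=C(n,r,\sigma,p,\tilde p).
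\]
The function $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\pm\infty$, and $\|u(t)\|_{L^2}$ is constant if $F=0$.

The same holds for $V+W$, with a constant depending also on $W$, whenever $W\in L^{\tilde r}L^{\tilde s}$ is real, $1\le\tilde r<\infty$ and $1/\tilde r+n/(2\tilde s)=1$.
\end{theorem}

\begin{remark}
The case $V=0$ of the last statement is the estimate of \cite{DPV}. The theorem applies whenever $\|V(t)\|_{L^{s,\infty}}\le M|t|^{-1/r}$. In particular it covers every measurable real $V$ with
\[
 |V|\le M|t|^{-1/r}|x|^{-n/s}\qquad\text{or}\qquad |V|\le\frac M{|t|+|x|^2},
\]
however large $M$ is. Since $[V]$ does not change under $V\mapsto V(t,x+y(t))$, the potential may also move along an arbitrary measurable path. Finitely many singular times are handled by subdividing $\R$.
\end{remark}

Among monotone bounds in time, the result is the best possible.

\begin{theorem}\label{th2}
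Let $1<r<\infty$, assume \eqref{crit}, and let $(p,q)$ be admissible with $p<\infty$. For a nonincreasing function $a:\,]0,\infty[\,\to[0,\infty[$ the following are equivalent:

(a) for each real $V$ with $\|V(t)\|_{L^s}\le a(t)$ there is a constant $C$ such that all solutions with $F=0$ satisfy $\|u\|_{L^p(0,\infty;L^q)}\le C\|u(1)\|_{L^2}$;

(b) $a\in L^{r,\infty}(0,\infty)$, that is, $\sup_t t^{1/r}a(t)<\infty$.
\end{theorem}

The theorem of \cite{DPV} gives (a) when $a\in L^r$.

\begin{example}\label{ex}
Let $u\in C([0,T[\,;H^1)$ solve $iu_t+\Delta u+|u|^{4/n}u=0$ and blow up at $T<\infty$. It is classical that $\|\nabla u(t)\|_{L^2}\ge c(T-t)^{-1/2}$ \cite{CW}. For mass close to that of the ground state, Merle and Rapha\"el \cite{MR} gained the sharp factor $(\log\log\frac1{T-t})^{1/2}$. For arbitrary mass, Kwak and Kwon \cite{KK} recently proved a sharp log-log bound for radial solutions. For nonradial solutions they excluded the self-similar rate by a compactness argument, which gives no rate. Theorem \ref{th1} gives one, with no symmetry assumption: there is $\nu=\nu(n)>0$ such that, for $t$ close to $T$,
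\begin{equation}\label{loglog}
 m(t):=\sup_{0\le\tau\le t}\sqrt{T-\tau}\,\|\nabla u(\tau)\|_{L^2}\ \ge\ c\Bigl(\log\log\frac1{T-t}\Bigr)^{\nu}.
\end{equation}
Here the constants $c,C$ may depend on $u$.

To see this, take $r=s=(n+2)/2$, $\sigma=\infty$, $p=q=2+4/n$ and $V=-|u|^{4/n}\one_{[0,t]}$, with the time origin moved to $T$. The Gagliardo--Nirenberg inequality gives $[V]^r\le Cm(t)^2$. Conservation of energy and the classical bound give $\|u(\tau)\|_{L^p}^p\ge c(T-\tau)^{-1}-C$. Integrating over $[0,t]$ and applying Theorem \ref{th1}, we get
\[
 c\log\frac1{T-t}-C\le C\exp\bigl(Cm(t)^{2\beta/r}\bigr),
\]
which is \eqref{loglog} with $\nu=r/(2\beta)$.
\end{example}

The next result shows that the main features of Theorem \ref{th1} cannot be removed. For $r=\infty$ the estimates already fail because of standing waves \cite[Theorem 1.3(i)]{DPV}.

\begin{theorem}\label{th3}
Let $(p,q)$ be admissible with $p<\infty$. Consider \eqref{eq} on $t>0$, with $F=0$ and $t_0=1$.

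(i) (Size of the constant) Let $1<r<\infty$. For all large $M$ there are a real $V$ with $\|V(t)\|_{L^s}\le Mt^{-1/r}$ and a solution $u\ne0$ with $\|u\|_{L^pL^q}\ge\exp(cM^r)\|u(1)\|_{L^2}$.

(ii) (Complex potentials) There are a complex $V$ with $|V|\le C/(t+|x|^2)$ and a solution with $\|u(t)\|_{L^2}\to\infty$ as $t\downarrow0$.

(iii) (Case $r=1$) There are a real $V$ with $|V|\le C/t$ and a solution $u\notin L^pL^q$.
\end{theorem}

\begin{remark}
Two questions are left open. First, part (i) forces $\beta\ge r$, but our $\beta$ is much larger. The value $\beta=r$ would give the sharp exponent $\nu=1/2$ in \eqref{loglog}. Second, our hypothesis is not invariant under rearrangements of time. We do not know whether \eqref{str} holds for every real $V\in L^{r,\infty}_tL^s_x$, or when $\sigma=r$.
\end{remark}

By (ii), the proof cannot be perturbative. The enemy is a solution which stays in a region $|x|\lesssim\sqrt t$ through many scales. Since $V$ is real, such a solution must have exponentially small tails (Lemma \ref{tails}). A Carleman estimate then squeezes it into a region too thin to be compatible with dispersion (Proposition \ref{conf}). This yields a local decay estimate, which can be summed over the scales.

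Several ingredients come from earlier work. Lemma \ref{carl} is a variant of the Carleman estimates of Kenig, Ponce and Vega \cite{KPV} and of Ionescu and Kenig \cite{IK}. As in \cite{KPV}, it rests on solving forward in time for one sign of $\xi_1$ and backward for the other. Kwak and Kwon \cite{KK} use the estimate of \cite{IK}, and the pseudoconformal map which sends a parabolic region to an elliptic one, for the nonlinear equation; the same two tools appear in Section \ref{s3}. The passage from a weighted $L^2$ bound to Strichartz estimates follows \cite{Ka,RS}.

\section{Proof of Theorem \ref{th1}: estimates on a unit interval}\label{s2}

\subsection{Notation}
By H\"older's inequality we may assume $\sigma<\infty$. The constants $C$ (large) and $c$ (small) depend only on $n,r,\sigma$, unless stated otherwise. We always take $M\ge2$, so that constants can be absorbed in $M^C$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\R^n)$ or an operator norm, and $D=-i\nabla$. A \emph{wave} is a solution with $F=0$. We fix a smooth radial $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, and put $\chi_\rho=\chi(x/\rho)$, $P_\rho=\chi(D/\rho)$.

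Choose $(r_0,s_0)$ satisfying \eqref{crit}, with $n/2<s_0<s$ and $r_0s/s_0<\sigma$. The pair $(p_0,q_0)=(2r_0',2s_0')$ is admissible, and $p_0,q_0>2$. In this section $t\in[0,1]$. We use the scale invariant spaces
\[
 X=L^\infty L^2\cap L^{p_0}L^{q_0},\qquad X'=L^1L^2+L^{p_0'}L^{q_0'},\qquad Y=L^1L^\infty+L^{r_0}L^{s_0},
\]
for which $\|Vu\|_{X'}\le\|V\|_Y\|u\|_X$.

Let $\VM$ be the set of real $V$ with $\|V\|_{L^\sigma(0,1;L^{s,\infty})}\le M$. If $[V]\le M$, the restriction of $V$ to any $[T,2T]$ is in $\VM$ after scaling and translating time. For $V\in\VM$ put $a(t)=\|V(t)\|_{L^{s,\infty}}$. Then
\begin{equation}\label{high}
 \|V(t)\one_{|V|>\lambda}\|_{L^{s_0}}\le Ca(t)^{s/s_0}\lambda^{1-s/s_0}.
\end{equation}
Taking $\lambda=M$ we get, for measurable $E\subset[0,1]$,
\begin{equation}\label{short}
 \|V\one_{t\in E}\|_Y\le CM|E|^c .
\end{equation}
For $H\ge1$, let $V_H$ be the restriction of $V$ to the set where $M/H<|V|\le MH$ and $a(t)\le MH$. By \eqref{high} and \eqref{short},
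\begin{equation}\label{VH}
 |V_H|\le MH,\qquad |\{x:V_H(t,x)\ne0\}|\le H^{2s},\qquad \|V-V_H\|_Y\le CMH^{-c}.
\end{equation}

By \eqref{short}, $[0,1]$ splits into $M^C$ intervals on which $\|V\|_Y$ is small. On each of them the contraction argument of \cite{DPV} gives a unitary propagator $U_V(t,t')$ with uniform Strichartz bounds. By unitarity, $\|u(t)\|$ changes by at most $C\|F\|_{X'}$ on each interval. Hence the solutions of \eqref{eq} satisfy
\begin{equation}\label{loc}
 \|u\|_X\le M^C\bigl(\|u(t_0)\|+\|F\|_{X'}\bigr).
\end{equation}

\subsection{Smoothing of the density}
We use Tao's bilinear theorem \cite{Ta}. After scaling and a Galilean transformation it reads as follows. If $\ell>\frac{n+3}{n+1}$, and $\hat f,\hat g$ are supported in cubes of side $c\lambda$ at mutual distance comparable to $\lambda$, then
\[
 \|e^{it\Delta}f\cdot e^{it\Delta}g\|_{L^\ell(\R^{1+n})}\le C\lambda^{n-\frac{n+2}\ell}\|f\|\,\|g\| .
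\]
Fix such an $\ell$ with $\ell<\frac{n+2}n$, and let $u,v$ be free waves of norm one. Decompose both into frequency cubes of side $c\lambda$. In $(P_{2\lambda}-P_\lambda)(u\bar v)$ only pairs of cubes at distance comparable to $\lambda$ contribute, and each cube belongs to boundedly many such pairs. Applying Cauchy--Schwarz and summing over $\lambda=2^j\rho$, $j\ge0$, we obtain
\begin{equation}\label{bil}
 \|(1-P_\rho)(u\bar v)\|_{L^\ell(\R^{1+n})}\le C\rho^{-c},\qquad \rho\ge1 .
\end{equation}

\begin{lemma}\label{smooth}
Let $u,v$ be waves of norm one for two potentials in $\VM$. Let $W\in\VM$ and $W^h(t,x)=W(t,x+h(t))$. Then
\begin{gather}
 \Bigl|\int_0^1\!\!\int(W^h-W)u\bar v\Bigr|\le M^C\|h\|_{L^\infty}^c,\label{sm1}\\
 \int_0^1\!\!\int|W||u|^2\le M^C\sup_{t,y}\|u(t)\|_{L^2(B(y,1))}^c.\label{sm2}
\end{gather}
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $J$ equal intervals. On each of them replace $u,v$ by the free waves with the same values at the left endpoint. By \eqref{short} and \eqref{loc}, the error in $L^\infty L^2$ is at most $M^CJ^{-c}$. Now \eqref{VH}, \eqref{loc} and \eqref{bil} give
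\[
 \Bigl|\iint(W-P_\rho W_H)u\bar v\Bigr|\le M^C\bigl(H^{-c}+HJ^{-c}+JH^C\rho^{-c}\bigr).
\]
Choose first $J$ and then $\rho$ comparable to large powers of $H$, so that the right side is at most $M^CH^{-c}$. The function $W^\sharp=P_\rho W_H$ satisfies
\[
 \|\nabla W^\sharp\|_{L^\infty}+\sup_t\sum_{k\in\mathbb Z^n}\ \sup_{k+[0,1]^n}|W^\sharp(t)|\le M^CH^C,
\]
and $(W^h)^\sharp=(W^\sharp)^h$. Hence the left side of \eqref{sm1} is at most $M^C(H^{-c}+H^C\|h\|_{L^\infty})$. Using $|W|$ in place of $W$, the left side of \eqref{sm2} is at most $M^C(H^{-c}+H^C\sup\|u(t)\|^2_{L^2(B(y,1))})$. Now optimize in $H$. When $\|h\|_{L^\infty}\ge1$, \eqref{sm1} follows directly from \eqref{loc}.
\end{proof}

Given a reference time $t_*$, define
\begin{equation}\label{Om}
 \Omega(t,t')=e^{-i(t-t_*)\Delta}\,U_V(t,t')\,e^{i(t'-t_*)\Delta}.
\end{equation}

\begin{lemma}\label{comm}
If $V\in\VM$, $|t_*|\le1$ and $t,t'\in[0,1]$, then
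\[
 \bigl\|[e^{i(\zeta\cdot x+y\cdot D)},\Omega(t,t')]\bigr\|\le M^C(|\zeta|+|y|)^c,\qquad \zeta,y\in\R^n .
\]
\end{lemma}

\begin{proof}
Let $h(t)=y-2(t-t_*)\zeta$. Conjugating $e^{i(\zeta\cdot x+y\cdot D)}$ by $e^{i(t-t_*)\Delta}$ gives the operator $e^{i(\zeta\cdot x+h(t)\cdot D)}$, which maps waves for $V$ to waves for $V^h$. So the commutator has the same norm as $U_{V^h}(t,t')-U_V(t,t')$. By Duhamel's formula, the matrix elements of this difference are integrals of the form \eqref{sm1}, with $W$ the restriction of $V$ to the interval between $t'$ and $t$.
\end{proof}

\subsection{A Carleman estimate}
The entire function
\[
 \Phi(z)=\pi^{-1/2}\int_0^\infty e^{-(z+\eta)^2}d\eta
\]
satisfies $\Phi(z)+\Phi(-z)=1$. For $k\ge0$ and $\delta>0$ let $\Phi_\mp=\Phi(\pm(D_1-ik)/\delta)$. For a triple $f=(f_0,f_1,F)$, with norm $\|f\|_*=\|f_0\|+\|f_1\|+\|F\|_{X'}$, put
\begin{multline*}
 \cG_{k,\delta}f(t)=\Phi_-\Bigl(e^{it\Delta}f_0-i\int_0^te^{i(t-\tau)\Delta}F\,d\tau\Bigr)\\
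 +\Phi_+\Bigl(e^{i(t-1)\Delta}f_1+i\int_t^1e^{i(t-\tau)\Delta}F\,d\tau\Bigr).
\end{multline*}
This function solves $iu_t+\Delta u=F$. Conversely, every solution of that equation equals $\cG_{k,\delta}(u(0),u(1),F)$.

\begin{lemma}\label{kernel}
For all $\kappa\ge0$,
\[
 \|e^{\kappa x_1}\cG_{k,\delta}f\|_X\le C\exp\bigl((\kappa-k)^2\delta^{-2}+\delta^2\kappa^2\bigr)\|e^{\kappa x_1}f\|_* .
\]
\end{lemma}

\begin{proof}
By approximation we may take $f$ smooth and compactly supported. For $0\le t\le1$, a shift of contour gives $e^{\kappa x_1}\Phi_-e^{it\Delta}e^{-\kappa x_1}=m_t(D_1)e^{it\Delta}$, where
\[
 m_t(\delta z)=e^{it\kappa^2}e^{2bz}\Phi(z+i\eta),\qquad b=t\kappa\delta\ge0,\quad\eta=(\kappa-k)/\delta .
\]
For real $z$ we have $|\Phi(z+i\eta)|\le e^{\eta^2}\Phi(z)$ and $|\Phi'(z+i\eta)|=\pi^{-1/2}e^{\eta^2-z^2}$. So $m_t$ vanishes at $+\infty$ and has total variation at most
\[
 e^{\eta^2}\int\bigl(2be^{2bz}\Phi(z)+\pi^{-1/2}e^{2bz-z^2}\bigr)dz\le2e^{\eta^2+b^2}.
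\]
Thus $m_t$ is a superposition of indicator functions of half-lines. It follows that $m_t(D_1)$ has norm at most $Ce^{\eta^2+\delta^2\kappa^2}$ on $L^2$, $L^{q_0}$ and $L^{q_0'}$, uniformly in $t$.

The terms containing $f_0$ or $F\in L^1L^2$ are now bounded by the free Strichartz estimate and Minkowski's inequality. For $F\in L^{p_0'}L^{q_0'}$, the $L^2$ bound at time $t$ is the dual Strichartz estimate applied to $m_{t-\tau}(D_1)F(\tau)$. The $L^{p_0}L^{q_0}$ bound follows from the dispersive estimate and the Hardy--Littlewood--Sobolev inequality. The terms with $\Phi_+$ involve $-1\le t\le0$ and are symmetric.
\end{proof}

Let $J\ge1$ be an integer and let $J\delta^2\le1$. A \emph{$(J,\delta)$-weight} is a continuous function $\phi$ on $\R$ which has slopes $J\delta,(J-1)\delta,\dots,0$ on consecutive intervals $E_J,E_{J-1},\dots,E_0$ covering $\R$, where $E_1,\dots,E_{J-1}$ have length at least $8/\delta$. Such a function is concave and bounded above.

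\begin{lemma}\label{carl}
There is $\epsilon_0=\epsilon_0(n,r,\sigma)>0$ such that, if $\|V\|_Y\le\epsilon_0$, then every wave $u$ and every $(J,\delta)$-weight $\phi=\phi(x_1)$ satisfy
\[
 \|e^\phi u\|_X\le CJ\bigl(\|e^\phi u(0)\|+\|e^\phi u(1)\|\bigr).
\]
\end{lemma}

\begin{proof}
Let $f=(u(0),u(1),Vu)$, so that $u=\cG_{j\delta,\delta}f$ for each $j$. Let $\phi_l$ be the affine function which equals $\phi$ on $E_l$, and let $m=|j-l|$. On $E_j$ we have
\[
 \phi-\phi_l\le-8(1+\dots+(m-1))=-4m(m-1).
\]
Lemma \ref{kernel} with $\kappa=l\delta$ therefore gives
\[
 \|e^\phi\one_{E_j}\cG_{j\delta,\delta}(\one_{E_l}f)\|_X\le Ce^{m^2-4m(m-1)}\|e^\phi\one_{E_l}f\|_* .
\]
Sum over $j$ and $l$. The finite quantity $\Sigma=\sum_j\|e^\phi\one_{E_j}u\|_X$ then satisfies
\[
 \Sigma\le CJ\bigl(\|e^\phi u(0)\|+\|e^\phi u(1)\|\bigr)+C\epsilon_0\Sigma ,
\]
and we absorb the last term.
\end{proof}

\subsection{Exponential tails for large real potentials}
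In the next lemma it is essential that $C_0$ does not depend on $M$.

\begin{lemma}\label{tails}
There are $C_0=C_0(n,r,\sigma)$ and $R\le M^C$ such that every wave $u$ of norm one for $V\in\VM$ satisfies, for all $t\in[0,1]$ and $d\in\R$,
\[
 \|\one_{x_1>d}u(t)\|\le C_0\bigl(\|\one_{x_1>0}u(0)\|+\|\one_{x_1>0}u(1)\|+e^{-d/R}\bigr).
\]
\end{lemma}

\begin{proof}
Write $\mu(t,d)=\|\one_{x_1>d}u(t)\|$, and let $R\ge1$ be arbitrary for the moment.

\emph{Step 1.} Every wave $v$ for a potential in $\VM$ satisfies
\begin{equation}\label{st1}
 \|\one_{x_1>0}v(t)\|\le C\sum_{\tau=0,1}\|\one_{x_1>-R}v(\tau)\|+M^CR^{-c}\|v(0)\| .
\end{equation}
Indeed, let $0\le\psi\le1$ be smooth, with $\psi=0$ on $]-\infty,-1]$ and $\psi=1$ on $[-1/2,\infty[$. Apply Lemma \ref{carl}, with $V=0$ and $\phi=\min(0,x_1)$, to the free wave $z(\tau)=e^{i(\tau-t)\Delta}v(t)$. This gives
\[
 \|\one_{x_1>0}v(t)\|\le C\sum_{\tau=0,1}\|\psi(x_1/R)z(\tau)\|+Ce^{-R/2}\|v(0)\| .
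\]
We have $z(\tau)=\Omega(t,\tau)v(\tau)$ with $t_*=\tau$. Since $|\zeta|^{c-1}\widehat{\psi'}(\zeta)$ is integrable, Fourier inversion and Lemma \ref{comm} give $\|[\psi(x_1/R),\Omega(t,\tau)]\|\le M^CR^{-c}$. This proves \eqref{st1}.

\emph{Step 2.} We localize the error term. With $w=\min(1,e^{x_1/R})$ and $\Theta=\sup_t\|wu(t)\|$, we claim that
\begin{equation}\label{st2}
 \mu(t,0)\le C\bigl(\mu(0,-R)+\mu(1,-R)\bigr)+M^CR^{-c}\Theta .
\end{equation}
Apply Lemma \ref{carl} with $J=1$, after rescaling, on each of the $M^C$ intervals where $\|V\|_Y\le\epsilon_0$. We get $\|wu\|_X\le M^C\Theta$. So $f=(u(0),u(1),Vu)$ satisfies $\|wf\|_*\le M^C\Theta$.

The slab $-3R\le x_1\le-2R$ contains $\lfloor\sqrt R\rfloor$ disjoint layers of width $\sqrt R$. One of them meets $\{V_H\ne0\}$ in a set of space-time measure at most $2H^{2s}R^{-1/2}$. Take $H$ to be a small power of $R$ in \eqref{VH}. We find $b\in[-3R,-2R]$ such that
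\begin{equation}\label{layer}
 \|V\one_{b<x_1<b+\sqrt R}\|_Y\le M^CR^{-c}.
\end{equation}
Split $u=u'+u''$, where $u'=\cG_{0,1}(\one_{x_1>b}f)$ and $u''=\cG_{0,1}(\one_{x_1\le b}f)$. We have $1\le e^3w$ for $x_1>b$, and $e^{x_1-b}\le e^3w$ for $x_1\le b$. So Lemma \ref{kernel}, with $\kappa=0$ and $\kappa=1$, yields
\begin{equation}\label{split}
 \|u'\|_X+\|e^{x_1-b}u''\|_X\le M^C\Theta .
\end{equation}
With $V'=V\one_{x_1>b}\in\VM$, the function $u'$ solves
\[
 iu'_t+\Delta u'=V'u'+V'u'' .
\]
By \eqref{layer} and \eqref{split}, $\|V'u''\|_{X'}\le M^C(R^{-c}+e^{-\sqrt R})\Theta$. Let $v$ be the wave for $V'$ with $v(0)=u'(0)$. Then \eqref{loc} and \eqref{split} give
\[
 \|v(0)\|\le M^C\Theta,\qquad \|\one_{x_1>-R}(u-v)\|_X\le M^CR^{-c}\Theta .
\]
Now \eqref{st1} for $v$ implies \eqref{st2}.

\emph{Step 3.} Translating \eqref{st2} in $x_1$, we obtain
\[
 \mu(t,d)\le C\sum_{\tau=0,1}\mu(\tau,d-R)+M^CR^{-c}\sup_\tau\sum_{j\ge0}e^{-j}\mu\bigl(\tau,d-(j+1)R\bigr).
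\]
For $\eta>0$ let $g(d)=\mu(0,0)+\mu(1,0)+e^{-d/(2R)}+\eta$. Then $\mu(\tau,d)\le g(d)$ for $\tau=0,1$, and $g(d-jR)\le e^{j/2}g(d)$. Hence the finite number $K=\sup_{t,d}\mu(t,d)/g(d)$ satisfies $K\le C+M^CR^{-c}K$. If $R$ is a large power of $M$, then $K\le2C$. Let $\eta\to0$ and rename $2R$ as $R$.
\end{proof}

\section{Proof of Theorem \ref{th1}: local decay}\label{s3}

In this section $t>0$, $V$ is real and $[V]\le M$. These assumptions are invariant under scaling, under orthogonal maps of $x$, and under time-dependent translations.

A direct computation shows that, if
\begin{equation}\label{lens}
 u(t,x)=\lambda^{-n/2}e^{i\lambda'|x|^2/(4\lambda)}\,v(\tau,z),\qquad \lambda=\lambda(t),\quad z=\frac x\lambda,\quad\frac{d\tau}{dt}=\lambda^{-2},
\end{equation}
then $iu_t+\Delta u=Vu$ becomes
\begin{equation}\label{lens2}
 iv_\tau+\Delta v-\tfrac14\lambda^3\lambda''|z|^2v=\lambda^2V(t,\lambda z)\,v .
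\end{equation}
Here we take $\lambda=(1+t)/2$, which gives the pseudoconformal map
\begin{equation}\label{pc}
 \tau=2\tanh(\tfrac12\log t),\qquad z=\frac{x/\sqrt t}{\cosh(\frac12\log t)} .
\end{equation}
It preserves the form of the equation and the $Y$ norm of the potential.

\subsection{Waves cannot stay in a parabolic region}

\begin{proposition}\label{conf}
For each $\alpha>0$ there is $C_\alpha$ such that, if $N\ge\exp(M^{C_\alpha})$, no wave $v$ of norm one satisfies
\begin{equation}\label{trap}
 \|\one_{|x|>N\sqrt t}\,v(t)\|\le N^{-\alpha}\qquad\text{for all }t\in[N^{-4},N^4].
\end{equation}
\end{proposition}

\begin{proof}
Assume \eqref{trap}. In this proof the constants may depend on $\alpha$.

\emph{Step 1: exponential tails.} Let $\mu(t,d)=\|\one_{x_1>d\sqrt t}\,v(t)\|$. Fix $\Lambda$ so large that $\Gamma=\frac12\cosh(\frac12\log\Lambda)$ satisfies $\Gamma^3\ge\Lambda\ge3$ and $\Gamma^{\alpha/2}\ge2C_0$.

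The map \eqref{pc} sends $[1/\Lambda,\Lambda]$ to an interval of length between $2$ and $4$. After rescaling it to $[0,1]$, the new potential is in $\mathcal V_{CM}$. Apply Lemma \ref{tails} to the half-spaces $z_1>d/2$ and $z_1>d$. By scale invariance we get, for all $t,d>0$ and some $1\le R\le M^C$,
\[
 \mu(t,d)\le C_0\bigl(\mu(t/\Lambda,\Gamma d)+\mu(t\Lambda,\Gamma d)+e^{-d/R}\bigr).
\]
Let $d\ge R$ and $t\in[N^{-1/2},N^{1/2}]$. Iterate this inequality $j$ times, where $j$ is the least integer with $\Gamma^j\ge N$. Since $\Lambda^j\le(\Gamma N)^3\le N^{7/2}$, the terms left at the end are controlled by \eqref{trap}. Therefore
\begin{equation}\label{exp}
 \mu(t,d)\le(2C_0)^jN^{-\alpha}+\sum_{l\ge0}(2C_0)^{l+1}e^{-\Gamma^ld/R}\le C\bigl(N^{-\alpha/2}+e^{-d/R}\bigr).
\end{equation}

\emph{Step 2: choice of a weight.} By \eqref{short} there is $h=M^{-C}$ such that $\|V\|_Y\le\epsilon_0$ on every interval $[te^{-h},te^h]$. Put
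\[
 T=4\tanh(h/2)\in[h,2h],\qquad\gamma=\cosh(h/2),\qquad y=x_1/\sqrt{Tt}.
\]
Let $Q$ be an integer comparable to a large power of $M$, so that
\[
 Q\ge10,\qquad Q\ge R/\sqrt T,\qquad 1-1/\gamma\ge1/Q .
\]
Define a $(J,\delta)$-weight with $J=Q^6$ and $\delta=Q^{-3}$ as follows. On $E_J=\,]-\infty,1]$ let $\phi(y)=Q^3y$. Let $E_{J-1},\dots,E_2$ have length $8Q^3$, and let $E_1$ end at $y=Q^{14}$. Then
\[
 \phi\le8Q^{12}+Q^{11}\le Q^{13},\qquad y\phi'(y)\ge Q^2\quad\text{for }1/Q\le y<Q^{14}.
\]
The second bound is clear for $y\le1$. For $y\ge1$, either $\phi'\ge Q^3/2$, or else $y\ge Q^9$ and $\phi'\ge Q^{-3}$. By concavity, $\phi(y/\gamma)\le\phi(y)-Q$ on $[1/Q,Q^{14}]$. Hence for all $y\in\R$
\begin{equation}\label{gain}
 e^{\phi(y/\gamma)}\le e^{-Q}e^{\phi(y)}+e^{Q^2}+e^{Q^{13}}\one_{y>Q^{14}} .
\end{equation}

\emph{Step 3: squeezing.} Let $Z(t)=\|e^{\phi(y)}v(t)\|$, so that $Z\le e^{Q^{13}}$. The map \eqref{pc} sends $[e^{-h},e^h]$ to an interval of length $T$. So Lemma \ref{carl} and scaling give
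\[
 Z(t)\le CQ^6\sum_\pm\|(e^{\phi(y/\gamma)}v)(te^{\pm h})\| .
\]
Choose $C_\alpha$ so that $\log N\ge Q^{14}$. By \eqref{exp}, $\|\one_{y>Q^{14}}v\|\le Ce^{-Q^{13}}$ at all times in $[N^{-1/2},N^{1/2}]$. As long as $te^{\pm h}$ lie in this interval, \eqref{gain} yields
\[
 Z(t)\le CQ^6\bigl(e^{-Q}\max_\pm Z(te^{\pm h})+e^{Q^2}\bigr)\le e^{-1}\max_\pm Z(te^{\pm h})+CQ^6e^{Q^2}.
\]
Starting from $t\in[1,2]$ we may iterate this $Q^{13}$ times, and we get $Z(t)\le CQ^6e^{Q^2}$. Since $\phi(2/Q)=2Q^2$ and $Tt\le4$, it follows that
\[
 \|\one_{x_1>4/Q}\,v(t)\|\le CQ^6e^{-Q^2},\qquad1\le t\le2 .
\]
The same holds with any $\pm x_i$ in place of $x_1$. Therefore, for $1\le t\le2$,
\[
 \tfrac12\le\|v(t)\|_{L^2([-4/Q,4/Q]^n)}\le CQ^{-n(\frac12-\frac1{q_0})}\|v(t)\|_{L^{q_0}} .
\]
This contradicts \eqref{loc} when $Q$ is a large enough power of $M$.
\end{proof}

\subsection{Decay between distant scales}

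\begin{proposition}\label{decay}
If $T_1/T_0\ge\exp\exp(M^C)$, then for all $y_0,y_1\in\R^n$
\[
 \bigl\|\one_{B(y_1,\sqrt{T_1})}\,U_V(T_1,T_0)\,\one_{B(y_0,\sqrt{T_0})}\bigr\|\le1/M .
\]
\end{proposition}

\begin{proof}
By a Galilean transformation and a translation we may assume $y_0=y_1=0$. Let $B=B(0,\sqrt{T_1})$. Suppose that $u$ is a wave of norm one, that $u(T_0)$ is supported in $B(0,\sqrt{T_0})$, and that $\|\one_Bu(T_1)\|>1/M$. Let $N=\exp(M^C)$ with $C$ large, and assume $\log(T_1/T_0)\ge N^3$. We shall construct a wave which violates Proposition \ref{conf}. We write $f\approx g$ if $\|f-g\|\le M^CN^{-c}$, with constants independent of $N$.

Define $\Omega$ by \eqref{Om} with $t_*=T_0$, and put $\tilde u(t)=e^{-i(t-T_0)\Delta}u(t)$. For $T_0\le t'\le t$, split $[t',t]$ at the points $2^jt'$ and apply Lemma \ref{comm} on each piece, after rescaling. Fourier inversion and summation of a geometric series give
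\begin{equation}\label{gc}
 \|[\chi_\rho,\Omega(t,t')]\|\le M^C(\sqrt t/\rho)^c,\qquad
 \|[P_\rho,\Omega(t,t')]\|\le M^C(\rho\sqrt{t'})^{-c}.
\end{equation}
The same bounds hold for the inverse $\Omega(t',t)$. In particular
\begin{equation}\label{xloc}
 \tilde u(t)\approx\chi_{N\sqrt t}\,\tilde u(t),\qquad t\ge T_0 .
\end{equation}

We first show that $g=\tilde u(T_1)$ has a substantial low frequency part. Let $\tau=T_1-T_0\ge T_1/2$ and $b=N^2/\sqrt{T_1}$. Write $1-P_b=\sum_jD_jm_j(D)$, with $|m_j|\le C/b$ and $|\nabla m_j|\le C/b^2$. The identity
\begin{equation}\label{J}
 x_je^{i\tau\Delta}=e^{i\tau\Delta}(x_j+2\tau D_j)
\end{equation}
gives
\[
 \|\one_Be^{i\tau\Delta}(1-P_b)\chi_{N\sqrt{T_1}}\|\le\frac C\tau\Bigl(\frac{N\sqrt{T_1}}b+\frac1{b^2}\Bigr)\le\frac CN .
\]
By \eqref{xloc}, $\one_Bu(T_1)\approx\one_Be^{i\tau\Delta}P_bg$. Hence $\|P_bg\|\ge1/(2M)$.

Next we find a gap in the spectrum of $g$. The annuli $N^{-3}\le|\xi|\sqrt{t_j}\le2N^5$, where $t_j=N^{20j}T_0$ and $1\le j\le\lceil N^2\rceil$, are disjoint. So the part of $g$ with frequencies in one of them has norm at most $1/N$. Rescale so that the corresponding $t_j$ equals $1$. Then $T_0\le N^{-8}$, $T_1\ge N^8$, $b\le N^{-2}$, and
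\[
 P_1g\approx P_\rho g\qquad\text{for }N^{-3}\le\rho\le N^5 .
\]

Let $v$ be the wave with $v(T_1)=e^{i(T_1-T_0)\Delta}P_1g$. Its norm is at least $\|P_bg\|\ge1/(2M)$. For $t\in[N^{-8},N^8]$ take $\rho=N/\sqrt t$. By \eqref{gc} and \eqref{xloc},
\[
 e^{-i(t-T_0)\Delta}v(t)=\Omega(t,T_1)P_1g\approx\Omega(t,T_1)P_\rho g\approx P_\rho\tilde u(t)\approx P_\rho\chi_{N\sqrt t}\,\tilde u(t).
\]
By \eqref{J}, $\|x_je^{i(t-T_0)\Delta}P_\rho\chi_{N\sqrt t}\|\le CN\sqrt t$. Chebyshev's inequality now gives
\[
 \frac{\|\one_{|x|>N^2\sqrt t}\,v(t)\|}{\|v(t)\|}\le M^CN^{-c}\le N^{-c/2},\qquad t\in[N^{-8},N^8].
\]
This contradicts Proposition \ref{conf}, applied with $N^2$ in place of $N$ and $\alpha=c/4$.
\end{proof}

\section{Proof of Theorem \ref{th1}: conclusion}

Let $M=2+[V]$. We work first on $t\ge0$. Put $I_j=[2^j,2^{j+1}[$, $A=|V|^{1/2}$, and
\[
 \cR_VF(t)=-i\int_0^tU_V(t,\tau)F(\tau)\,d\tau,\qquad
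 \cD_VF=\cR_V(\one_{t>t_0}F)+\cR_V^*(\one_{t<t_0}F).
\]
Thus $\cD_V$ is the Duhamel operator based at $t_0$. We write $L^2_{t,x}$ for $L^2(]0,\infty[\times\R^n)$.

\subsection{Free estimates}
For admissible pairs with $q,\tilde q>2$, and for $j\ge l$, we claim that
\begin{equation}\label{off}
 \|\one_{I_j}\cR_0\one_{I_l}\|_{L^{\tilde p'}L^{\tilde q'}\to L^pL^q}\le C2^{-c(j-l)},
\end{equation}
with constants depending on the pairs. For $j\le l+1$ this is \eqref{str} with $V=0$. Otherwise we scale to $j=0$. The operator is then bounded from $L^1L^1$ to $L^\infty L^\infty$, uniformly in $l$. Interpolate this bound, with a small weight $\vartheta$, with the Strichartz estimate for the spatial exponents $(1-\vartheta)q$ and $(1-\vartheta)\tilde q$. We get a bound from $L^{\tilde p_2'}L^{\tilde q'}$ to $L^{p_2}L^q$, with $p_2>p$ and $\tilde p_2>\tilde p$. H\"older's inequality on $I_0$ and on $I_l$ gives \eqref{off}.

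Let $(r_1,s_1)$ satisfy \eqref{crit} with $s_1=2s$, and let $(p_1,q_1)=(2r_1',2s_1')$. On $I_0$ we have
\[
 \|V\one_{|V|>M}\|_{L^{r_0}L^{s_0}}+\|V\one_{|V|\le M}\|_{L^{r_1}L^{s_1}}\le CM .
\]
By H\"older's inequality and scaling,
\[
 \|\one_{I_j}Ag\|_{L^2_{t,x}}\le CM^{1/2}\sum_{i=0,1}\|g\|_{L^{p_i}(I_j;L^{q_i})} .
\]
Together with \eqref{off} and duality, this gives
\begin{equation}\label{AA}
 \|\one_{I_j}A\cR_0A\one_{I_l}\|\le CM2^{-c(j-l)} .
\end{equation}
Thus $A\cR_0A$ is bounded on $L^2_{t,x}$, and a $TT^*$ argument gives $\|Ae^{it\Delta}f\|_{L^2_{t,x}}\le CM^{1/2}\|f\|$. Summing \eqref{off} in the same way, with $\ell^{\tilde p'}\subset\ell^2\subset\ell^p$, we get for all admissible pairs
\begin{equation}\label{AF}
 \|A\cD_0F\|_{L^2_{t,x}}\le CM^{1/2}\|F\|_{L^{\tilde p'}L^{\tilde q'}},\qquad
 \|\cD_0AG\|_{L^pL^q}\le CM^{1/2}\|G\|_{L^2_{t,x}} .
\end{equation}
For the pair $(\infty,2)$, these follow instead from the bound on $Ae^{it\Delta}$ and its dual.

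\subsection{The perturbed estimate}
Assume for now that $V$ vanishes outside a compact subinterval of $]0,\infty[$. We prove that
\begin{equation}\label{kato}
 \|A\cR_VA\|_{L^2_{t,x}\to L^2_{t,x}}\le\exp(M^C).
\end{equation}
Let $K$ be a large constant, to be chosen, and let $L$ be an integer comparable to $\exp(M^{CK})$. Fix $j$, and put
\[
 m=j-L,\qquad V'=V\one_{t\ge2^m},\qquad\Gamma_{jl}=\|\one_{I_j}A\cR_{V'}A\one_{I_l}\| .
\]
By \eqref{loc} and unitarity, $\Gamma_{jl}\le M^C$ for all $l\le j$. For $l<m$ we have two better bounds.

First, the identity $\cR_{V'}=\cR_0+\cR_{V'}V'\cR_0$ and \eqref{AA} give
\begin{equation}\label{G1}
 \Gamma_{jl}\le CM2^{-c(j-l)}+\sum_{i=m}^jM^C2^{-c(i-l)}\le M^C2^{-c(m-l)} .
\end{equation}

Second, let $G$ be a unit vector of $L^2_{t,x}$ supported in $I_l\times\R^n$. On $I_j$, the function $u=\cR_{V'}AG$ is a wave of norm at most $M^C$. Let $t\in I_j$, and let $g$ be a unit vector of $L^2$ supported in a ball of radius $2^{j/2}$. Apply Proposition \ref{decay} to $V'$, with $M^K$ in place of $M$, and take adjoints. We find that for $\tau\in I_l$ the function $U_{V'}(\tau,t)g$ has norm at most $M^{-K}$ on every ball of radius $2^{l/2}$. By \eqref{sm2}, rescaled to $I_l$,
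\[
 |\langle u(t),g\rangle|\le\|\one_{I_l}A\,U_{V'}(\cdot,t)g\|_{L^2_{t,x}}\le M^{C-cK}.
\]
So $u(t)$ has norm at most $M^{C-cK}$ on every ball of radius $2^{j/2}$. A second application of \eqref{sm2}, now on $I_j$, gives $\Gamma_{jl}\le M^{C-cK}$.

Take the geometric mean of this bound and \eqref{G1}, and choose $K$ large. We obtain
\[
 \Gamma_{jl}\le\varepsilon_{m-l}\quad(l<m),\qquad\text{where}\quad\varepsilon_i=M^{C-cK}2^{-ci},\quad\sum_{i\ge1}\varepsilon_i\le\tfrac12 .
\]

Now let $G\in L^2_{t,x}$ be arbitrary and $u=\cR_VAG$. Put $a_j=\|\one_{I_j}Au\|_{L^2_{t,x}}$ and $g_j=\|\one_{I_j}G\|_{L^2_{t,x}}$. Since $u=\cR_{V'}(AG+(V-V')u)$, we have
\[
 a_j\le M^C\sum_{l=j-L}^jg_l+\sum_{l<j-L}\varepsilon_{j-L-l}\,(g_l+a_l).
\]
Only finitely many $a_j$ are nonzero. So Young's inequality gives $\|a\|_{\ell^2}\le LM^C\|g\|_{\ell^2}$, which proves \eqref{kato}.

Let $z=e^{i(t-t_0)\Delta}u_0+\cD_0F$. The solution of \eqref{eq} is $u=z+\cD_V(Vz)$. By \eqref{kato}, its adjoint, and the free estimates,
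\begin{equation}\label{Au}
 \|Au\|_{L^2_{t,x}}\le C\exp(M^C)\bigl(\|u_0\|+\|F\|_{L^{\tilde p'}L^{\tilde q'}}\bigr).
\end{equation}

\subsection{Existence and uniqueness}
For a general $V$, let $u_\epsilon$ be the solution with potential $V\one_{\epsilon<t<1/\epsilon}$. Put $G_\epsilon=\one_{\epsilon<t<1/\epsilon}\,\mathrm{sgn}(V)Au_\epsilon$, so that $u_\epsilon=z+\cD_0AG_\epsilon$. By \eqref{Au}, $G_\epsilon$ converges weakly in $L^2_{t,x}$ to some $G$ along a sequence $\epsilon\to0$.

Define $u=z+\cD_0AG$. Since $A\cD_0A$ is bounded, $G=\mathrm{sgn}(V)Au$. Thus $u$ solves \eqref{eq}, and \eqref{AF} and \eqref{Au} give \eqref{str} with the stated constant. By the dual of the bound on $Ae^{it\Delta}$, and the dual Strichartz estimate for $F$, the function $e^{-it\Delta}u(t)$ is continuous on $[0,\infty[$ and has a limit at infinity.

The half-line $t\le0$ reduces to this one through $u\mapsto\bar u(-t)$, and the two solutions are joined at $t=0$. When $F=0$, the local theory shows that $\|u(t)\|$ is constant on each open half-line, hence on $\R$ by continuity. Applied to the difference of two solutions, this also gives uniqueness.

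Finally, let $W\in L^{\tilde r}L^{\tilde s}$. The pair $(p,q)=(2\tilde r',2\tilde s')$ is admissible, and multiplication by $W$ maps $L^pL^q$ to $L^{p'}L^{q'}$. As in \cite{DPV}, split $\R$ into finitely many intervals on which $C_V\|W\|_{L^{\tilde r}L^{\tilde s}}\le1/2$, and solve by contraction, treating $Wu$ as a source. Uniqueness and conservation of the norm follow as above. This completes the proof of Theorem \ref{th1}. \qed

\section{Proof of the counterexamples}

By \cite[Theorem 1.3(i)]{DPV} there are a real $W\in C_0^\infty$ and a nonzero $\varphi\in\bigcap_kH^k$ with $-\Delta\varphi+W\varphi=-\varphi$.

\subsection{Proof of Theorem \ref{th2}}
Theorem \ref{th1} shows that (b) implies (a). For the converse we use the patching construction of \cite{DPV}. If (b) fails, there are disjoint intervals $[T_k/2,T_k]$ with $T_ka(T_k)^r\to\infty$. On the $k$-th interval let
\[
 V=\lambda_k^2W(\lambda_kx),\qquad\text{where}\quad\lambda_k^{2/r}\|W\|_{L^s}=a(T_k),
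\]
and let $V=0$ elsewhere. Then $\|V(t)\|_{L^s}\le a(t)$. Consider the wave which equals $\lambda_k^{n/2}e^{i\lambda_k^2t}\varphi(\lambda_kx)$ on the $k$-th interval. It has $L^2$ norm $\|\varphi\|$, while its $L^pL^q$ norm is at least $(T_k\lambda_k^2/2)^{1/p}\|\varphi\|_{L^q}\to\infty$. So (a) fails. \qed

\subsection{Proof of Theorem \ref{th3}, part (i)}
The mechanism is the exponentially small tunnelling which underlies the log-log law \cite{MR}. For small $b>0$, use \eqref{lens} with $\lambda=\sqrt{2bt}$ and $\tau=(\log t)/(2b)$, and take $V=\lambda^{-2}W(x/\lambda)$. Then $\|V(t)\|_{L^s}=Mt^{-1/r}$ with $M^r=\|W\|_{L^s}^r/(2b)$. Equation \eqref{lens2} becomes
\begin{equation}\label{rep}
 iv_\tau=Hv,\qquad H=-\Delta+W(z)-\tfrac14b^2|z|^2 .
\end{equation}
Moreover $\|u\|_{L^pL^q}^p=\int\|v(\tau)\|_{L^q}^p\,d\tau$.

Let $E$ be the lowest Dirichlet eigenvalue of $H$ on the ball $|z|<1/b$, and let $\psi$ be a real normalized eigenfunction. Testing with a cut-off of $\varphi$ shows that $E\le-3/4$ for small $b$. In Agmon's identity
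\[
 \int|\nabla(e^{|z|/2}\psi)|^2+\bigl(W-\tfrac14b^2|z|^2-E-\tfrac14\bigr)e^{|z|}\psi^2\,dz=0,
\]
the coefficient of $e^{|z|}\psi^2$ is at least $1/4$ outside the support of $W$, and is bounded below on it. Hence $\|e^{|z|/2}\psi\|_{H^1}\le C$, uniformly in $b$.

It follows that $\psi_b=\chi(4bz)\psi$ satisfies $\|(H-E)\psi_b\|\le Ce^{-1/(8b)}$, and that it has norm at least $1/2$ on a fixed ball. By unitarity, the solution of \eqref{rep} with $v(0)=\psi_b$ satisfies
\[
 \|v(\tau)-e^{-iE\tau}\psi_b\|\le C\tau e^{-1/(8b)},\qquad\tau\ge0 .
\]
So $\|v(\tau)\|_{L^q}\ge c$ for $0\le\tau\le e^{1/(16b)}$. Thus $\|u\|^p_{L^pL^q}\ge ce^{1/(16b)}$, while $\|u(1)\|\le1$. \qed

\subsection{Proof of Theorem \ref{th3}, parts (ii) and (iii)}
For (ii), take $u=(t+|x|^2)^{-n}$ and $V=(iu_t+\Delta u)/u$. Then $|V|\le C/(t+|x|^2)$, and $\|u(t)\|=Ct^{-3n/4}$.

For (iii) we use the construction of von Neumann and Wigner. Let $\psi\ne0$ be a real solution of $\psi''+z^2\psi/4=0$ on $\R$. The Liouville--Green asymptotics give $\psi=O(|z|^{-1/2})$ and $\psi'=O(|z|^{1/2})$ at infinity. Put
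\[
 \theta(z)=\int_0^z\psi^2,\qquad g(\theta)=\frac1{1+\theta^2},\qquad f=\psi\,g(\theta).
\]
Then $\int f^2\,dz\le\int g^2\,d\theta<\infty$, and $f''+z^2f/4=W_1f$, where
\[
 W_1=4\psi\psi'\,\frac{g'(\theta)}{g(\theta)}+\psi^4\,\frac{g''(\theta)}{g(\theta)}
\]
is real and bounded. Hence $v=\prod_jf(z_j)$ is a stationary solution of \eqref{rep}, with $b=1$ and with $\sum_jW_1(z_j)$ in place of $W$. The corresponding potential satisfies $|V|\le C/t$, and $\|u\|_{L^pL^q}^p=\int_\R\|v\|_{L^q}^p\,d\tau=\infty$. \qed

\end{document}
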